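\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Failure of the Caffarelli--Gidas--Spruck theorems]{Failure of the Caffarelli--Gidas--Spruck theorems for the critical fractional $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $n\ge1$ and $sp\in(0,n)$, and let $p$ be large. We show that the Euler--Lagrange equation of the fractional Sobolev inequality,
$$(-\Delta_p)^su=u^{\frac{np}{n-sp}-1}\quad\text{in }\R^n,$$
has a continuum of bounded positive solutions of infinite energy. Hence the Liouville classification, Schoen's Harnack inequality and the universal local energy bound all fail for this equation. We also construct positive solutions with an isolated singularity that are not asymptotic to any solution of Fowler type. All these solutions are infinite towers of bubbles, in which each ratio of consecutive scales can be chosen freely from two possibilities.
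\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
For $1<p<n$, the positive finite-energy solutions of
\begin{equation}\label{local}
-\Delta_pu=u^{\frac{np}{n-p}-1}\quad\text{in }\R^n
\end{equation}
are the Talenti bubbles, that is, the normalized extremals of the Sobolev inequality \cite{Sc,Ve}. The stability theory for critical points rests on this fact. Nonnegative almost solutions of bounded energy split into bubbles \cite{St,MW}. For $p=2$ the splitting was quantified in \cite{CFM,FG,DSW}. For general $p$ and one bubble, Liu and Zhang \cite{LZ} obtained the sharp estimate, building on \cite{FZ}; see also \cite{CG}.

\subsection{Rigidity without energy bounds}
For $p=2$ much more is true, and no assumption on the energy is needed.
\begin{enumerate}[(A)]
\item Every positive entire solution is a bubble (Caffarelli, Gidas and Spruck \cite{CGS}).
\item Positive solutions in $B_3$ satisfy Schoen's inequality $\sup_{B_1}u\cdot\inf_{B_2}u\le C$, and their energy in $B_1$ is universally bounded (see \cite{LiZ}).
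\item Near a nonremovable isolated singularity, a positive solution is asymptotic to a Fowler solution, which is periodic in $\log|x|$ after rescaling \cite{CGS,KMPS}.
\end{enumerate}
Zhang \cite{Zh} recently proved (A) and a Schoen-type inequality for \eqref{local}, and Yang \cite{Ya} studied the isolated singularities and the Fowler solutions of that equation. For the fractional Laplacian, (A) is due to Chen, Li and Ou \cite{CLO} and to Li \cite{Li}, and isolated singularities were analyzed in \cite{CJSX}. Thus the rigidity (A) survives when the operator is made either nonlinear or nonlocal. We show that it is lost when the operator is both.

\subsection{The fractional $p$-Laplacian}
Let $0<s<1$ and $sp<n$, and put
$$q=\frac{np}{n-sp},\qquad \beta=\frac{n-sp}p=\frac nq,\qquad [u]^p=\iint\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy.$$
On $D^{s,p}=\{u\in L^q(\R^n):[u]<\infty\}$ we have $[u]^p\ge S\|u\|_q^p$, with a sharp constant $S>0$. The Euler--Lagrange equation is
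\begin{equation}\label{eq}
(-\Delta_p)^su=u^{q-1}.
\end{equation}
A \emph{solution in} an open set $\Omega$ is a function $u\ge0$ in $W^{s,p}_{\rm loc}(\Omega)\cap L^q_{\rm loc}(\Omega)$ such that $u^{p-1}(1+|x|)^{-n-sp}\in L^1(\R^n)$ and
$$\iint\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))(\varphi(x)-\varphi(y))}{|x-y|^{n+sp}}\,dx\,dy=\int u^{q-1}\varphi\,dx\qquad\forall\,\varphi\in C_c^\infty(\Omega).$$
The dilations $u\mapsto\Lambda^\beta u(\Lambda\,\cdot)$ act on solutions.

The closest earlier work concerns finite energy. Brasco, Mosconi and Squassina \cite{BMS} found the decay rate $|x|^{-(n-sp)/(p-1)}$ of the extremals. Brasco, Squassina and Yang \cite{BSY} proved a Struwe-type decomposition, with profiles that are unclassified solutions of the limit equation. Symmetry and asymptotics of finite-energy solutions are studied in \cite{XY,LSW}. To our knowledge, no bounded positive entire solution of infinite energy was known.

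\begin{theorem}\label{main}
Let $n\ge1$ and $0<\sigma<n$. There is $p_0=p_0(n,\sigma)$ such that the following holds for $p\ge p_0$ and $s=\sigma/p$. Equation \eqref{eq} has a continuum of bounded, positive, radially nonincreasing solutions in $\R^n$, no two related by a dilation, each of which satisfies
$$C_u^{-1}|x|^{-\beta}\le u(x)\le C_u|x|^{-\beta}\quad\text{for }|x|\ge1.$$
In particular $\int_{\R^n}u^q\,dx=\infty$.
\end{theorem}

So (A) fails. The dilates $u_R=R^\beta u(R\,\cdot)$, with $R\to\infty$, show that both parts of (B) fail too, whatever power of the infimum is used.

\begin{corollary}
For these $n,s,p$ there are positive entire solutions $u_R\le C_u|x|^{-\beta}$ of \eqref{eq} with
$$\inf_R\inf_{B_2}u_R>0,\qquad \sup_{B_1}u_R\to\infty,\qquad\int_{B_1}u_R^q\,dx\to\infty.$$
\end{corollary}

Call $u$ \emph{asymptotically periodic} if $\Lambda^\beta u(\Lambda x)/u(x)\to1$ as $x\to0$, for some $\Lambda\ne1$. This holds whenever $u/\bar u\to1$ for a function $\bar u$ with $|x|^\beta\bar u$ periodic in $\log|x|$. The next theorem disproves (C).

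\begin{theorem}\label{sing}
Let $n,s,p$ be as in Theorem \ref{main}. Equation \eqref{eq} has a continuum of positive radial solutions in $\R^n\setminus\{0\}$, no two related by a dilation, that are comparable to $|x|^{-\beta}$ everywhere and are not asymptotically periodic. It has another such continuum consisting of solutions that are comparable to $|x|^{-\beta}$ near $0$, are not asymptotically periodic, and satisfy $\int_{|x|>1}u^q\,dx<\infty$.
\end{theorem}

We do not know the least admissible $p_0$, nor whether these phenomena occur for $s$ close to $1$. The proof has three ingredients.\\
\textbf{Level variables.} We describe a radial function by the distribution of its mass $u^q\,dx$ over the levels $y=-\log u$. For large $p$, the seminorm essentially couples only levels at distance $L=\log(n/\sigma)$.\\
\textbf{Combs.} As a result, the mass of an almost extremal sits near an arithmetic progression of step $L$. We call this a comb. Its first tooth has mass bounded from below, so a bubble cannot slide along its own comb by growing a new tooth gradually.\\
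\textbf{Locking.} Two bubbles attract each other much more strongly when their combs are aligned than when they are not. The interaction therefore has local minima as a function of the ratio of the scales. We use them to build towers of $k$ bubbles, with estimates independent of $k$, and then let $k\to\infty$.

The last step follows the spirit of the multibump constructions of Coti Zelati--Rabinowitz \cite{CR} and S\'er\'e \cite{Se}, and of lattice pinning in the anti-integrable limit \cite{AA}. It requires neither uniqueness nor nondegeneracy of extremals. We also use Nehari's idea of maximizing over amplitudes, Lions' concentration-compactness \cite{Lio}, an Agmon-type weighted estimate, and Moameni's argument \cite{Mo} for removing a convex constraint.

Section 2 introduces the level variables. Section 3 describes almost extremals, Section 4 constructs finite towers, and Section 5 proves Theorems \ref{main} and \ref{sing}.

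\medskip
\noindent\textbf{Notation.} Throughout, $p$ is large and
$$\theta=\frac\sigma n,\quad\alpha=\frac1{1-\theta}=\frac qp,\quad L=\log\frac1\theta,\quad\epsilon=p^{-1/2},\quad\rho=p^{-1/3},\quad N=\lfloor p^{1/20}\rfloor,\quad\eta=e^{-N^2}.$$
The constants $c,C>0$ and the rates in $o(\cdot)$, as $p\to\infty$, depend only on $n$ and $\sigma$. In particular they do not depend on the number of bubbles. A quantity is \emph{negligible} if it is $O(e^{-cN^2})$. This property is preserved under multiplication by $p^C$ or $e^{CN}$.

\section{The energy in level variables}

Let $\mathcal C$ be the cone of nonnegative, radially nonincreasing functions in $D^{s,p}$. For a finite measure $m\ge0$ on $\R$, of total mass $|m|$, put
$$V_m(y)=\int_{(-\infty,y)}e^{qz}\,dm(z),\qquad f_m=qe^{-qy}V_m=\kappa*m,\qquad\kappa(y)=qe^{-qy}1_{\{y>0\}}.$$
Let $u_m$ be the radially nonincreasing function with $|\{u_m>e^{-y}\}|=V_m(y)$. Then $m$ is the image of $u_m^q\,dx$ under $-\log u_m$, and $|m|=\int f_m=\|u_m\|_q^q$. Dilations of $u_m$ correspond to translations of $m$. We drop the subscript $m$ when no confusion can arise.

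For $0\le r<1$ and $0\le\xi\le1$ define
$$H(r)=\int_{|x|>1}\frac{dx}{|x-re_1|^{n+\sigma}},\qquad g(\xi)=\int_0^\xi\frac{H(t^{1/n})}{H(0)}\,dt,\qquad h(\xi)=\frac{g(\xi)}\xi.$$
Let $G$ be the probability density on $(0,\infty)$ proportional to $(1-e^{-d})^{p-2}e^{-(q-p+1)d}$. The layer-cake formula gives
\begin{equation}\label{cake}
[u]^p=2p(p-1)\iint_{0<\lambda<\lambda'}(\lambda'-\lambda)^{p-2}\int_{\{u>\lambda'\}}\int_{\{u\le\lambda\}}\frac{dx\,dx'}{|x-x'|^{n+\sigma}}\,d\lambda\,d\lambda'.
\end{equation}
If $\{u>\lambda'\}$ and $\{u>\lambda\}$ are concentric balls of volumes $A\le B$, the inner double integral is a constant times
$$I(A,B)=B^{1-\theta}g(A/B)=AB^{-\theta}h(A/B).$$
Substituting $\lambda'=e^{-a}$ and $\lambda=e^{-b}$, we find that $[u_m]^p$ is a constant multiple of
$$E(m)=\iint_{a<b}G(b-a)f(a)f(b)^{-\theta}h\Big(\frac{V(a)}{V(b)}\Big)\,da\,db,$$
where the integrand is zero if $f(a)=0$. Put $S_0=\inf E(m)/|m|^{1-\theta}$ and $K=G/S_0$, and define
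$$e_m(a,b)=K(b-a)f(a)f(b)^{-\theta}h\Big(\frac{V(a)}{V(b)}\Big),\qquad\E_m(A)=\iint_{a\in A,\ b>a}e_m,\qquad\E(m)=\E_m(\R).$$
Symmetric decreasing rearrangement does not increase the seminorm \cite{AL}. Hence
\begin{equation}\label{sob}
\E(m)=[u_m]^p/S\ge|m|^{1-\theta},
\end{equation}
and this inequality is sharp. We also write $\E(u)=[u]^p/S$ for $u\in D^{s,p}$. The following facts are proved in the appendix.

\begin{lemma}\label{kernel}
\begin{enumerate}
\item $g$ is convex, $h$ is increasing, and $1\le h\le C(1-\xi)^{-\sigma}$. Moreover $h-1+\xi h'\le C\xi^{1/n}$ for $\xi\le\frac12$, and $\xi(1-\xi)g'+\xi^2(1-\xi)^2g''\le Cg$.
\item $(1+d^{-\sigma})G(d)\le C\epsilon^{-1}\exp(-cp\min\{|d-L|,|d-L|^2\})$. For each fixed $R$ and large $p$, $G\ge c(R)/\epsilon$ on $[L-R\epsilon,L+R\epsilon]$. On $[L-2\rho,L+2\rho]$ we have $|(\log G)'|\le Cp\rho$.
\item $c\epsilon^\theta\le S_0\le C\epsilon^\theta$.
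\end{enumerate}
\end{lemma}

A pair $a<b$ is \emph{typical} if $|b-a-L|\le\rho$. It \emph{meets} a set if $[a,b]$ does. We denote by $\langle\psi\rangle_y$ the mean of $\psi$ over $(-\infty,y)$ with respect to $dV$. We denote by $\langle\psi\rangle_{a,b}$ the sum of its means over $(-\infty,a)$ and over $[a,b)$. Means over null sets are zero.

\begin{lemma}\label{basic}
\begin{enumerate}
\item At each pair $(a,b)$,
$$e_{m+m'}\le\Big(\frac{f_m(b)}{f_{m+m'}(b)}\Big)^\theta e_m+\Big(\frac{f_{m'}(b)}{f_{m+m'}(b)}\Big)^\theta e_{m'}\le e_m+e_{m'}.$$
\item $e_m(a,b)$ is increasing in $V(a)$ and decreasing in $V(b)$. It decreases when the same positive constant is subtracted from both. In particular $e_{1_{[y,\infty)}m}\le1_{\{a>y\}}e_m$.
\item Let $\psi$ be bounded and $t_0\in\R$, and let $e',e''$ be the derivatives of $t\mapsto e_{e^{t\psi}m}(a,b)$ at $t=0$. With $e=e_m(a,b)$ and $\xi=V(a)/V(b)$,
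\begin{gather*}
|e'-(1-\theta)t_0e|\le Ce\,\langle|\psi-t_0|\rangle_{a,b},\\
|e''-(1-\theta)^2t_0^2e|\le Ce\,\big(|t_0|\langle|\psi-t_0|\rangle_{a,b}+\langle(\psi-t_0)^2\rangle_{a,b}\big),\\
e'=e\Big(\langle\psi\rangle_a-\theta\langle\psi\rangle_b+\frac{\xi h'(\xi)}{h(\xi)}(\langle\psi\rangle_a-\langle\psi\rangle_b)\Big)\quad\text{if }0<\xi<1.
\end{gather*}
In particular $|\log(e_{e^\psi m}/e_m)|\le C\|\psi\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a factor depending only on $(a,b)$, $e_m$ equals $I(V(a),V(b))$. The function $Bg(A/B)$ is convex and $1$-homogeneous, hence subadditive, which gives (1). Part (2) follows from the two formulas for $I$.

For (3), homogeneity reduces the estimates to $t_0=0$. Regard $I$ as a function of $\log A$ and $\log(B-A)$. By Lemma \ref{kernel}(1), its first and second derivatives are bounded by $CI$. The first and second $t$-derivatives of these two variables are the mean and the variance of $\psi$ over $(-\infty,a)$ and over $[a,b)$. The formula for $e'$ is a direct computation.
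\end{proof}

Since $f(b)$ appears with a negative power, we must keep it from being too small. A \emph{gauge} is a positive function $W$ with $|W'|\le W$. For an interval $Z$ we use the gauge $W_Z=e^{-\dist(\cdot,Z)}$. A \emph{filler of height $t$} for $W$ is a measure $\nu$ whose density lies between $tW/10$ and $10tW$. Then $ctW\le f_\nu\le CtW$. Put $K^\circ(d)=K(d)1_{\{|d-L|\le\rho/2\}}$.

\begin{lemma}\label{fill}
Let $\nu$ be a filler of height $t\in[\eta,1]$ for $W$. Then $\E(\nu)\le p^Ct^{1-\theta}\int W^{1-\theta}$. If $m\ge\nu$ and $f_m(a),f_m(b)\le Cqe^{b-a}W(a)$, then
$$e_m(a,b)\le K^\circ(b-a)f_m(a)f_m(b)^{-\theta}+W(a)^{1-\theta}R(b-a),$$
where $R\ge0$ is a fixed function with $\int R\le e^{-cp^{1/3}}$.
\end{lemma}

When $W=W_Z$ and $f_m\le Cq$, the hypothesis on $f_m$ holds for every pair meeting $Z$.

\begin{proof}
Let $d=b-a$ and $\xi=V(a)/V(b)$. We have $f(b)\ge cte^{-d}W(a)$ and
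$$V(b)\le Ce^dW(a)e^{qb},\qquad V(b)-V(a)\ge cte^{-d}W(a)e^{qb}\min\{d,1\}/q.$$
This bounds $1-\xi$ from below, and Lemma \ref{kernel} gives
$$e_m\le(p/t)^CW(a)^{1-\theta}e^{Cd}(1+d^{-\sigma})G(d).$$
Taking $m=\nu$ and $t=1$, and then using homogeneity, we obtain the first claim. The integral of $(p/\eta)^Ce^{Cd}(1+d^{-\sigma})G$ over $|d-L|>\rho/2$ is at most $e^{-cp^{1/3}}$. For $|d-L|\le\rho/2$ we have $\xi=e^{-qd}f(a)/f(b)\le e^{-cp}$, so $h(\xi)\le1+e^{-cp}$. The second claim follows.
\end{proof}

Let $\ell=\sqrt N$, and suppose that $m([y,y+1])\le CM$ for all $y$, where $M\ge1$. A \emph{cut} of $m$ at $\bar y$ is a measure
$$m^{\bar y}=e^{-(y-\bar y)_+}1_{(-\infty,\bar y+\ell)}\,m+\nu,$$
where $\nu$ is a filler of height $Mqe^{-\ell}$ for $W_{[\bar y,\bar y+\ell]}$. We call $\bar y$ \emph{cheap} if $(m+\E_m)([\bar y-2L,\bar y+\ell])=o(M)$. By the pigeonhole principle, every interval of length $cN$ on which $m+\E_m$ has mass at most $CM$ contains a cheap point.

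\begin{lemma}\label{cut}
If $\bar y$ is cheap, then $m^{\bar y}-1_{(-\infty,\bar y)}m$ has mass $o(M)$, and
$$\E(m^{\bar y})\le\E_m((-\infty,\bar y))+o(M).$$
\end{lemma}

\begin{proof}
The first claim is clear. For the second we may assume $M=1$, by homogeneity. Write $\psi=e^{-(y-\bar y)_+}$, $t=qe^{-\ell}$, $W=W_{[\bar y,\bar y+\ell]}$ and $\tilde f=f_{m^{\bar y}}$. Note that $p^Ct^{1-\theta}=o(1)$.

If $b<\bar y$, then $e_{m^{\bar y}}\le e_m+e_\nu$. On $[\bar y+\ell,\infty)$ we have $\tilde f\le Cq\psi=CtW$. Hence Lemma \ref{fill} applies to all pairs with $b\ge\bar y$, and only the typical ones need further attention. For these,
$$\tilde f(a)\le C\psi(a)f(a)1_{\{a\le\bar y+\ell\}}+CtW(a),\qquad\tilde f(b)\ge c\max\{\psi(b)f(b),tW(b)\}.$$
The first term in the maximum is admissible for $b\le\bar y+\ell$ because $\psi$ is nonincreasing, and for $b>\bar y+\ell$ because $\psi f\le CtW$ there. So these pairs contribute at most $C\E_m([\bar y-2L,\bar y+\ell])+p^Ct^{1-\theta}=o(1)$.
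\end{proof}

\section{Concentration estimate for almost extremals}

For an integrable function $\varphi\ge0$ put
$$D_\varphi(a)=\int_{|b-a-L|\le\rho}K(b-a)\varphi(b)^{-\theta}\,db,\qquad\E^\circ(\varphi)=\int\varphi D_\varphi.$$
Then $\E^\circ(f_m)\le\E(m)$. Let $F$ be a subset of the window $a+L+[-\rho,\rho]$. Jensen's inequality and Lemma \ref{kernel} give, with $G=G(\cdot-a)$,
\begin{equation}\label{jensen}
D_\varphi(a)\ge c\Big(\int_FG\Big)^{1+\theta}\Big(\epsilon\int_FG\varphi\Big)^{-\theta}\ge c\Big(\int_FG\Big)^{1+\theta}\Big(\int_F\varphi\Big)^{-\theta}.
\end{equation}

\begin{lemma}\label{model}
For every integrable $\varphi\ge0$ we have $\E^\circ(\varphi)\ge(1-o(1))\|\varphi\|_1^{1-\theta}$.
\end{lemma}

\begin{proof}
We may assume $\|\varphi\|_1=1$ and $\E^\circ(\varphi)\le2$. Let $\varphi_j=\int_{jL}^{(j+1)L}\varphi$ and $\Phi_j=\varphi_j+\varphi_{j+1}+\varphi_{j+2}$. By \eqref{jensen}, $\sum\varphi_j\Phi_j^{-\theta}\le C$. Young's inequality gives $\varphi_j^{1-\theta}\le C\varphi_j\Phi_j^{-\theta}+\frac16\Phi_j^{1-\theta}$. Summing over finite ranges of $j$ and absorbing, we get $\sum\varphi_j^{1-\theta}\le C$. Hence the gauge $W=\varphi*e^{-|\cdot|}$ satisfies $\int W^{1-\theta}\le C$.

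Let $m=(\varphi+\eta W)\,dy$ and $\kappa_0=\kappa1_{[0,p^{-3/4}]}$. Then $\int\kappa_0=1-o(1)$ and
$$\max\{\kappa_0*\varphi,c\eta W\}\le f_m\le\kappa_0*\varphi+C\eta W\le CqW.$$
By \eqref{sob} and Lemma \ref{fill},
$$1\le\E(m)\le\iint K^\circ(b-a)\,(\kappa_0*\varphi)(a)\,(\kappa_0*\varphi)(b)^{-\theta}\,da\,db+o(1).$$
Jensen's inequality gives $(\kappa_0*\varphi)^{-\theta}\le(1+o(1))\,\kappa_0*\varphi^{-\theta}$. On the support of $K^\circ$, shifting the argument by at most $p^{-3/4}$ changes $K$ by a factor $e^{O(p^{-1/12})}$. So the double integral is at most $(1+o(1))\E^\circ(\varphi)$.
\end{proof}

Given $\gamma>0$, the \emph{comb} at $X\in\R$ is the set
$$T(X)=\bigcup_{j\in\Z,\ 0\le j\le\sqrt N}[X+jL-\gamma,X+jL+\gamma].$$

\begin{prop}\label{comb}
There is $\mu=\mu(n,\sigma)\in(0,1)$ with the following property. If $|m|=1+o(1)$ and $\E(m)\le1+o(1)$, then there are $X\in\R$ and $\gamma=o(1)$ such that
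$$m(\R\setminus T(X))=o(1),\qquad m([X-\gamma,X+\gamma])\ge\mu-o(1).$$
The rates in the conclusion depend only on $n$, $\sigma$ and the rates in the hypothesis.
\end{prop}

\begin{proof}
By the usual argument by contradiction, it suffices to consider a sequence $p\to\infty$ and to prove the following. After translations and along a subsequence, $m$ converges narrowly to a probability measure on $L\Z$ that has a leftmost atom, of mass at least $\mu$. We may work with $f\,dy$, which has the same limit points as $m$. Write $D=D_f$.

\step{Step 1: The limit lives on $L\Z$.} At some point $D\le2$. By \eqref{jensen} we may therefore translate so that $\int_{-\rho}^\rho f\ge c$. Let $m_\infty$ be a limit on $[-\infty,\infty]$, so that $m_\infty(\{0\})>0$. For $\lambda,A>0$ let
$$\psi(y)=\big(1+\exp(\lambda|y|+A\dist(y,L\Z))\big)^{-1}.$$
Across a typical pair, $\log\psi$ and $\log(1-\psi)$ change by at most $\lambda L+o(1)$. Since $\alpha-\alpha\theta=1$,
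$$\E^\circ(\psi^\alpha f)+\E^\circ((1-\psi)^\alpha f)\le(e^{\alpha\theta\lambda L}+o(1))\,\E^\circ(f).$$
Lemma \ref{model} now gives $\|\psi\|_{L^\alpha(m_\infty)}+\|1-\psi\|_{L^\alpha(m_\infty)}\le e^{\alpha\theta\lambda L}$. As $\lambda\to0$ and $A\to\infty$, $\psi$ tends to $\frac121_{L\Z}$, and we obtain equality in Minkowski's inequality. So $1_{L\Z}$ is constant $m_\infty$-almost everywhere, that is, $m_\infty(L\Z)=1$.

\step{Step 2: The first tooth.} It suffices to show that each of the numbers $m_\infty((-\infty,jL])$ is zero or at least $\mu$. We may take $j=0$, and we call this number $t$. Let
$$B=\{y\in(3L/4,5L/4):D(y)>2\},\qquad\varphi=f1_{(L/2,\infty)\setminus B}.$$
The windows of all points $a>L/2$ lie in the region where $\varphi=f$. Hence, by Lemma \ref{model},
$$1-t-\int_Bf-o(1)\le\E^\circ(\varphi)\le1+o(1)-\int_{-\infty}^{L/2}fD-2\int_Bf.$$
That is,
\begin{equation}\label{first}
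\int_{-\infty}^{L/2}fD+\int_Bf\le t+o(1).
\end{equation}
By \eqref{jensen}, $\int G(b-a)f(b)\,db\ge c/\epsilon$ whenever $D(a)\le2$. Integrating in $a$, we get $|\{D\le2\}|\le C_0\epsilon$.

For $a<L/8$, let $F$ be the part of the window of $a$ on which $D>2$. Then $\int_FG\ge c$ by Lemma \ref{kernel}(2), applied with $R=C_0$. Also $F\subset(-\infty,3L/4]\cup B$, so $\int_Ff\le2t+o(1)$ by \eqref{first}. Thus \eqref{jensen} gives $D(a)\ge c(t+o(1))^{-\theta}$. Inserting this in \eqref{first}, we obtain $ct^{1-\theta}\le t$. Hence $t=0$ or $t\ge\mu$.
\end{proof}

\section{Construction of finite towers}

Fix $k\ge2$ and $N_1,\dots,N_{k-1}\in\{N,N+2\}$. A point $x\in\R^k$ is \emph{admissible} if
\begin{equation}\label{adm}
|x_{i+1}-x_i-N_iL|\le L/2\qquad(1\le i<k).
\end{equation}
Put $c_0=-\infty$, $c_k=+\infty$ and $c_i=x_i+NL/2$ for $1\le i<k$. Let $Z_i=[c_{i-1},c_i)\cap\R$.

\begin{prop}\label{tower}
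There are $p_0(n,\sigma)$ and $\gamma=o(1)$ with the following property. For $p\ge p_0$, every $k\ge2$ and every choice of the $N_i$, there are an admissible $x$ and a measure $m$ such that $u_m\in\mathcal C$ solves $(-\Delta_p)^su=Su^{q-1}$ in $\R^n$, and for all $i$
\begin{equation}\label{structure}
(m+\E_m)(Z_i)\le C,\qquad m(Z_i\setminus T(x_i))=o(1),\qquad m([x_i-\gamma,x_i+\gamma])\ge\tfrac34\mu.
\end{equation}
\end{prop}

We first set up the variational problem. Fix $\tau_0\in(0,\frac1{10})$ with $(1-\theta)e^{3\theta\tau_0}\le1-\theta/2$, and put $\delta=\min\{\mu,\tau_0\}/100$ and $\Lambda=2+6/\delta$. We attach the following objects to $x$.
\begin{itemize}
\item $\chi_1,\dots,\chi_k$ is the continuous partition of unity that is affine on each $[c_j-1,c_j+1]$, with $\chi_i=1_{Z_i}$ elsewhere. For $\tau\in\R^k$ we put $\psi_\tau=\sum\tau_i\chi_i$ and $m_\tau=e^{\psi_\tau}m$.
\item $\omega_i=\omega(\cdot-x_i)$, where $\omega$ is continuous with values in $[0,1]$, equals $1$ on $[-L/4,NL/9]$, and vanishes outside $[-L/2,NL/8]$. We write $1-\sum\omega_i=\sum_{i=0}^k\omega_{i+1/2}$, where $\omega_{i+1/2}$ is the part lying between $\{\omega_i=1\}$ and $\{\omega_{i+1}=1\}$. The first and last of these functions live on half-lines.
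\item $I_i=[x_i-L/8,x_i+L/8]$, and $\zeta_i=\zeta(\cdot-x_i)$ for a fixed $\zeta\in C_c^1((-L/4,L/4))$ with $\zeta(y)=y$ on $[-L/6,L/6]$.
\end{itemize}
With $\Theta(r)=r^2/(1+r^2)$, define
\begin{align*}
J(m)&=\E(m)-(1-\theta)|m|,\qquad J_x(m)=J(m)+\sum_i\Theta\Big(\int\zeta_i\,dm\Big),\\
P(m,x)&=\sum_{i=1}^k\Big[\Big(\Big|\int\omega_i\,dm-1\Big|-\delta\Big)_++\Big(\frac\mu2-m(I_i)\Big)_+\Big]+\sum_{i=0}^k\Big(\int\omega_{i+1/2}\,dm-\delta\Big)_+,\\
\Psi(m,x)&=\max_{|\tau|_\infty\le\tau_0}J_x(m_\tau)+\Lambda P(m,x).
\end{align*}
We minimize $\Psi$ over admissible $x$ and finite measures with $\E(m)<\infty$. The penalty $P$, and the terms containing $\Theta$, are $C$-Lipschitz in total variation. By Lemma \ref{basic}(3), $e_{m_\tau}$ is comparable to $e_m$ for bounded $\tau$. We use this fact without further mention.

\begin{proof}[Proof of Proposition \ref{tower}]
\leavevmode

\step{Step 1: A minimizer exists.} Normalize $x_1=0$. Since $\Psi\ge\E(m)+(\Lambda-1)|m|-Ck$, a minimizing sequence $(m^l,x^l)$ has bounded mass and energy. Along a subsequence $x^l\to x$, and $m^l\to m+t_-\delta_{-\infty}+t_+\delta_{+\infty}$ narrowly on $[-\infty,\infty]$.

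For fixed $\tau$, the functions $u_{m^l_\tau}$ converge to $u_{m_\tau}$ almost everywhere, and the mass lost in the limit is $t_\tau=e^{\tau_1}t_-+e^{\tau_k}t_+$. The Brezis--Lieb lemma \cite{BL} and the Sobolev inequality give
$$\liminf\Psi(m^l,x^l)\ge J_x(m_\tau)+\Lambda P(m,x)+\big[t_\tau^{1-\theta}-t_\tau+\Lambda(t_-+t_+-2\delta)_+\big].$$
The bracket is nonnegative: if $t_-+t_+\le\frac12$ then $t_\tau\le1$, and otherwise the last term exceeds $t_\tau$. Thus $(m,x)$ is a minimizer.

\step{Step 2: Each block is a comb.} Let $M=1+\max_i(m+\E_m)(Z_i)$ and fix $i$. Choose cheap points
$$y_-\in x_{i-1}+[NL/4,NL/3],\qquad y_+\in x_i+[2NL/3,3NL/4].$$
If $i=1$ we take $y_-=-\infty$, and if $i=k$ we take $y_+=\infty$; the corresponding cuts are then omitted. The interval $Y=[y_-,y_+)$ contains the support of $\chi_i$.

We replace $m$ on $Y$ by a new bubble. Take a probability measure with $\E\le1+1/p$, and use Proposition \ref{comb} to translate its comb to $x_i$. Restrict it to $[x_i-L/8,\infty)$, and cut it at a cheap point of $x_i+[NL/20,NL/10]$. Call the result $\mathfrak m$. Apart from its filler, $\mathfrak m$ lives where $\omega_i=\chi_i=1$. So Lemmas \ref{basic}(2) and \ref{cut} give
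$$J(\mathfrak m_\tau)\le e^{(1-\theta)\tau_i}-(1-\theta)e^{\tau_i}+o(1)\le\theta+o(1),\qquad\int\zeta_i\,d\mathfrak m_\tau=o(1).$$
Let $\tilde m=m^{y_-}+\mathfrak m+1_{[y_+,\infty)}m$. Put $M_i=\int\omega_i\,dm$, $g_\pm=\int_Y\omega_{i\pm1/2}\,dm$, and
$$P_i=(|M_i-1|-\delta)_++(\mu/2-m(I_i))_++(g_--\delta)_++(g_+-\delta)_+.$$
The function $(\cdot-\delta)_+$ is superadditive on $[0,\infty)$, so $P(\tilde m,x)\le P(m,x)-P_i+o(M)$.

Let $\tilde\tau$ realize the maximum in $\Psi(\tilde m,x)$. Let $\tau$ be any point of the box that agrees with $\tilde\tau$ except possibly in the $i$-th entry. Then $(m^{y_-})_{\tilde\tau}$ is a cut of $m_\tau$, and $m_{\tilde\tau}=m_\tau$ on $[y_+,\infty)$. We combine $\Psi(m,x)\le\Psi(\tilde m,x)$ with Lemmas \ref{basic} and \ref{cut}. The contributions from outside $Y$ cancel, and we obtain
\begin{equation}\label{localmin}
\E_{m_\tau}(Y)-(1-\theta)m_\tau(Y)+\Theta\Big(\int\zeta_i\,dm_\tau\Big)+\Lambda P_i\le\theta+o(M).
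\end{equation}
Since $m_\tau(Y)\le2m(Y)\le4+2P_i$, it follows that $\E_{m_\tau}(Y)+(\Lambda-2)P_i\le5+o(M)$. Taking the index $i$ that realizes $M$, we find $M\le C$.

Consequently $P_i\le\delta$ for every $i$, so $|M_i-1|\le2\delta$ and $g_\pm\le2\delta$. By the intermediate value theorem we can now choose $\tau_i$ so that $m_\tau(Y)=1$. The measure $m^0=(1_{[y_-,\infty)}m_\tau)^{y_+}$ differs from $1_Ym_\tau$ by a mass $o(1)$, and
$$1-o(1)\le\E(m^0)\le\E_{m_\tau}(Y)+o(1).$$
Together with \eqref{localmin}, this gives
$$\E_{m_\tau}(Y)=1+o(1),\qquad P_i=o(1),\qquad\int\zeta_i\,dm_\tau=o(1).$$
Hence Proposition \ref{comb} applies to $m^0$ and gives a point $X$.

We claim that $X=x_i+o(1)$. The first tooth has $m$-mass at least $\mu/2-o(1)>g_-+g_+$. So it meets the support of $\omega_i$, and $X\ge x_i-L/2-o(1)$. Since $m(I_i)\ge\mu/2-o(1)$, some tooth meets $I_i$, and this can only be the first one. Then $o(1)=\int\zeta_i\,dm_\tau$ equals $X-x_i$ times the mass of that tooth, up to $o(1)$. This proves the claim.

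Finally, cut $1_{[x_i-L,\infty)}m_\tau$ at a cheap point of $x_i+[NL/20,NL/10]$. The result has mass $1+o(1)$, so \eqref{sob} gives $\E_{m_\tau}([x_i-L,x_i+NL/10])\ge1-o(1)$.

After enlarging $\gamma=o(1)$, we have proved \eqref{structure}, together with
\begin{equation}\label{gap}
\E_m\big(Z_i\setminus[x_i-L,x_i+NL/10]\big)=o(1),\qquad\int\zeta_i\,dm=o(1).
\end{equation}
In particular $f\le Cq$. Moreover, for each $i$ there is a $\tau$ in the box with
\begin{equation}\label{unit}
e^{\tau_i}M_i=1+o(1),\qquad\E_{m_\tau}(Z_i)=1+o(1).
\end{equation}

\step{Step 3: Bad pairs carry no energy.} Call a pair \emph{good} if it is typical and $f(a),f(b)>\eta$, and \emph{bad} otherwise. We claim that, for every $\bar y\in\R$, the quantities
\begin{equation}\label{bad}
\iint_{\text{bad pairs meeting }[\bar y,\bar y+2]}e_m\qquad\text{and}\qquad\iint_{a>\bar y+1}e_m\,\frac{V(\bar y)}{V(a)}
\end{equation}
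are negligible.

Let $Z=[\bar y-2L,\bar y+2+2L]$, and let $\nu$ be the filler with $f_\nu=\eta W_Z$. Let $\Omega$ consist of the pairs with $f(b)\le f_\nu(b)$ and of the nontypical pairs meeting $Z$. Apply Lemma \ref{basic}(1) to all pairs, except for the nontypical ones meeting $Z$, to which we apply Lemma \ref{fill}. Uniformly for $\tau$ in the box, this gives
$$J_x((m+\nu)_\tau)\le J_x(m_\tau)-c\iint_\Omega e_m+O(e^{-cN^2}).$$
The change in $P$ is negligible, so by minimality $\iint_\Omega e_m$ is negligible. If $f(a)\le f_\nu(a)$ and $f(b)>f_\nu(b)$, then $e_m\le e_\nu$ by Lemma \ref{basic}(2). Hence the pairs with an endpoint in $\{f\le\eta W_Z\}$ have negligible total energy. This proves the claim for the first quantity.

If $f(a)>\eta W_Z(a)$, then $V(\bar y)/V(a)\le Cq\eta^{-1}e^{-(q-1)(a-\bar y)}$. Since $\E_m$ is bounded on unit intervals, the claim for the second quantity follows.

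\step{Step 4: The amplitudes.} For $1\le j<k$, let $O_j(a)$ be the set of $z$ such that the segment between $z$ and $a$ meets $(c_j-1,c_j+1)$. Put $\pi_j(a,b)=\langle1_{O_j(a)}\rangle_{a,b}$, and $\pi_0=\pi_k=0$. Then
\begin{equation}\label{pi}
\iint e_m\pi_j=o(1).
\end{equation}
Indeed, pairs to the left of $c_j-1$ do not contribute. Pairs meeting $[c_j-1,c_j+2]$ have energy $o(1)$, by \eqref{gap} and \eqref{bad}. For the remaining pairs $\pi_j\le V(c_j+1)/V(a)$, and \eqref{bad} applies again.

Let $|\tau|_\infty\le2\tau_0$. We use Lemma \ref{basic}(3) with $t_0$ equal to the value of the weight at $a$. If $\chi_i(a)>0$, it gives
$$e_{m_\tau}=e^{(1-\theta)\psi_\tau(a)}e_m+O\big((\pi_{i-1}+\pi_i)e_m\big).$$
Write $\hat M_i=e^{\tau_i}M_i$. Then \eqref{structure}, \eqref{gap}, \eqref{unit} and \eqref{pi} yield
$$\int\chi_i\,d\E_{m_\tau}=\hat M_i^{1-\theta}+o(1),\qquad\int\chi_i\,dm_\tau=\hat M_i+o(1).$$
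For $w\in\R^k$ we also have
$$(\psi_w(z)-\psi_w(a))^2\le4\sum_j(w_j^2+w_{j+1}^2)1_{O_j(a)}(z),\qquad\psi_w^2\le\sum_iw_i^2\chi_i.$$
Let $\Phi(\tau)=J_x(m_\tau)$. By Lemma \ref{basic}(3), \eqref{pi} and the Cauchy--Schwarz inequality,
\begin{align*}
\partial_i\Phi&=(1-\theta)(\hat M_i^{1-\theta}-\hat M_i)+o(1),\\
D^2\Phi[w,w]&\le\sum_i\big((1-\theta)^2\hat M_i^{1-\theta}-(1-\theta)\hat M_i+o(1)\big)w_i^2\le-c|w|^2.
\end{align*}
The terms containing $\Theta$ are included in $o(1)$, by \eqref{gap}. The last inequality uses $|\log\hat M_i|\le3\tau_0$ and the choice of $\tau_0$.

Thus $\Phi$ is strictly concave on the doubled box. Its maximum over the original box is attained at an interior point $\tau^*$, where $\hat M_i=1+o(1)$. It follows that $P(m_{\tau^*},x)=0$ and $\Psi(m_{\tau^*},x)=\Phi(\tau^*)\le\Psi(m,x)$. We replace $m$ by the minimizer $m_{\tau^*}$, to which Steps 2 and 3 also apply. From now on:
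\begin{itemize}
\item $M_i=1+o(1)$, and $P$ vanishes near $(m,x)$;
\item $\tau=0$ is the unique maximizer of $J_x(m_\tau)$ in the box.
\end{itemize}

\step{Step 5: The first variation.} Let $\psi\ge0$ be bounded. As $t\to0$, the maximizers $\tau(t)$ in $\Psi(e^{t\psi}m,x)$ tend to $0$. The function $J_x(e^{t\psi}m_\tau)$ is $C^1$ in $(t,\tau)$, so
$$\Psi(e^{t\psi}m,x)\le\Psi(m,x)+t\,\partial_tJ_x(e^{t\psi}m)|_{t=0}+o(|t|).$$
By minimality this derivative vanishes. In view of \eqref{gap}, we obtain $0\le\iint e'\le\int\psi\,dm$.

Suppose now that $\sum_{j\in\Z}\sup_{[j,j+1]}\psi\le e^{CN}$. Let $\psi^+(y)$ and $\psi^-(y)$ be the supremum and the infimum of $\psi$ on $[y-\rho,y]$. We have $|e'|\le Ce_m\langle\psi\rangle_{a,b}$. Splitting $\psi$ over unit intervals and using \eqref{bad}, we see that bad pairs contribute a negligible amount to $\iint e'$.

On a good pair, $V(a)/V(b)\le e^{-cp}$, and $V(y-r)/V(y)\le Cq\eta^{-1}e^{-qr}$ for $y\in\{a,b\}$ and $r>0$. So, up to errors whose integral is negligible, we may drop the term containing $h'$ in the formula for $e'$, and assume $\psi^-(y)\le\langle\psi\rangle_y\le\psi^+(y)$. Therefore, up to negligible errors,
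\begin{gather}
\theta\iint_{\rm good}e_m\,\psi^-(b)\le\iint_{\rm good}e_m\,\psi^+(a),\label{ELa}\\
\iint_{\rm good}e_m\,\big(\psi^-(a)-\theta\psi^+(b)\big)\le\int\psi\,dm.\label{ELb}
\end{gather}

\step{Step 6: Tails of misaligned combs.} In this step and the next we show that the inequalities \eqref{adm} are strict. Suppose that equality holds for some $i$. Translate so that $x_i=0$. Then $x_{i+1}=t_*L$ with $t_*=N_i\pm\frac12$. We write $t=y/L$ and $\|t\|=\dist(t,\Z)$.

\emph{Upper bound.} Let $\lambda=\max\{\frac9{10},1-\frac\theta2\}$, so that $\lambda<1<\alpha\lambda$. Put
\begin{gather*}
\varphi_0(t)=\lambda t_++3t_-+10N\|t\|,\\
\varphi(t)=\min\{\lambda(t+N),\ 3(2N-t),\ \varphi_0(t),\ \varphi_0(t-t_*)\},\qquad\psi(y)=e^{L\varphi(y/L)}.
\end{gather*}
The function $\varphi$ is $11N$-Lipschitz and satisfies $-3\le\varphi(t+1)-\varphi(t)\le\lambda$. Also $N\rho=o(1)$. On typical pairs we therefore have
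$$\psi^-(a)-\theta\psi^+(b)\ge(1-\theta^{1-\lambda}-o(1))\psi(a),\qquad\psi(b)\ge c\psi(a).$$
We also have $\int\psi^\alpha\,dm\le C\int\psi^\alpha f$. So Lemma \ref{model}, \eqref{ELb} and \eqref{bad} give
$$\|\psi\|_{L^\alpha(m)}\le C\E^\circ(\psi^\alpha f)\le C\int\psi\,d\E_m\le C\int\psi\,dm+1.$$
Outside $[-NL,2NL]$ the weight $\psi$ decays exponentially, and this region contributes at most $C$ to $\int\psi\,dm$. On the combs $T(x_j)$ we have $\psi\le e^{o(N)}$. The rest of $[-NL,2NL]$ has mass $o(1)$, so by H\"older's inequality it contributes $o(1)\|\psi\|_{L^\alpha(m)}$. Absorbing this term, we get
\begin{equation}\label{agmon}
\int\psi^\alpha\,dm\le e^{o(N)},\qquad f\le q\psi^{-\alpha}\int\psi^\alpha\,dm\le e^{o(N)}\psi^{-\alpha}.
\end{equation}
Define the following sets of points $y=tL$:
\begin{align*}
F&=\{t<0.55N\}\cup\{t<1.45N,\ \|t\|<\tfrac14\},\\
B&=\{|t-0.55N|\le2,\ \|t\|\ge\tfrac15\}\cup\{|t-1.45N|\le2,\ \|t\|\le\tfrac3{10}\}\\
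&\qquad\cup\{0.55N-2\le t\le1.45N+2,\ \tfrac15\le\|t\|\le\tfrac3{10}\}.
\end{align*}
If $(a,b)$ is typical and $a\notin B$, then $[a-\rho,a]\cup[b-\rho,b]$ lies either in $F$ or in its complement.

Since $t_*$ is a half-integer, $\|t\|\le\frac3{10}$ implies $\varphi_0(t-t_*)\ge2N$. Inspecting the four terms of $\varphi$, we find that $\varphi\ge1.3N$ on $B$, and $\varphi\ge\lambda N-C$ on $F\cap\{|t-N_i|\le2\}$. Thus \eqref{agmon} gives
\begin{equation}\label{small}
f\le\eta':=e^{-1.2\alpha NL}\ \text{ on }B,\qquad m(F\cap\{|t-N_i|\le2\})\le e^{-\alpha\lambda NL+o(N)}.
\end{equation}

\emph{Lower bound.} For $0\le j\le2N$ let $r_j=L/20+2j\rho\le L/16$ and $A_j=jL+[-r_j,r_j]$. By \eqref{jensen} and \eqref{structure}, $\E_m(A_0)\ge\int_{A_0}fD_f\ge c$. Apply \eqref{ELa} to the indicator of $(j+1)L+[-r_j-2\rho,r_j+\rho]$. Together with \eqref{bad}, it gives $\E_m(A_{j+1})\ge\theta\E_m(A_j)$, up to a negligible error.

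Hence the good pairs that start in $A_{N_i-1}$ have energy at least $c\theta^N=ce^{-NL}$. They end in $A_{N_i}$. So there is an interval $I\subset A_{N_i}$ of length $1/q$ such that
\begin{equation}\label{Gamma}
\iint_\Gamma e_m\ge ce^{-NL}/q,\qquad\Gamma=\{\text{good pairs with }a\in A_{N_i-1},\ b\in I\}.
\end{equation}

\step{Step 7: Realigning the combs.} We separate the tower into two parts and shift the second one. Let $Z=[0,2NL]$ and $\nu=\eta'W_Z\,dy$, and put
$$m'=1_Fm+\nu,\qquad m''=1_{\R\setminus F}m+\nu.$$
We claim that there is a function $r(a,b)\ge0$ with $\iint r\le p^Ce^{-1.2NL}$ such that
\begin{equation}\label{split}
e_{m'}+e_{m''}\le e_m+r\ \text{ everywhere},\qquad e_{m''}\le r\ \text{ on }\Gamma.
\end{equation}

For pairs to the left of $Z$ this follows from Lemma \ref{basic}(1). For pairs to the right of $Z$, parts (1) and (2) of that lemma give $e_{m''}\le e_m+e_\nu$. There $f_{m'}$ is comparable to $\eta'W_Z$, so Lemma \ref{fill} absorbs $e_{m'}$ into $r$.

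For pairs meeting $Z$, Lemma \ref{fill} applies to both measures and leaves only typical pairs. For these $f_{m'}(b),f_{m''}(b)\ge c\eta'$. If $a\in B$, then $f_{m'}(a),f_{m''}(a)\le C\eta'$ by \eqref{small}, and both terms go into $r$. Otherwise $[a-\rho,a]\cup[b-\rho,b]$ lies on one side, say in $F$, as it does on $\Gamma$. Since $qe^{-q\rho}=o(\eta')$, we then have
$$f_{m''}(a)\le C\eta',\qquad f_{m'}(a)\le f(a)+C\eta',\qquad f_{m'}(b)\ge\max\{f(b),c\eta'\}.$$
This proves \eqref{split}.

The first tooth at $x_{i+1}$ lies outside $F$. It contains a set of diameter $1/q$ and mass at least $c/q$. Hence $f_{m''}\ge c$ on an interval $I'$ of length $1/q$, at distance $o(1)$ from $x_{i+1}$. Choose $v$ with $I'+v=I$. Let $\tilde m$ be the sum of $m'$ and the translate of $m''$ by $v$. Let $\tilde x_j=x_j$ for $j\le i$, and $\tilde x_j=x_j+v$ for $j>i$. Then $|\tilde x_{i+1}-N_iL|\le L/8$, so $\tilde x$ is admissible.

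By \eqref{small}, $f_{m'}=o(1)$ on $I$. So in Lemma \ref{basic}(1) the coefficient of $e_{m'}$ is at most $\frac12$ on $\Gamma$. With \eqref{split}, this gives
\begin{equation}\label{gain}
\E(\tilde m)\le\E(m)-\frac12\iint_\Gamma e_m+p^Ce^{-1.2NL}.
\end{equation}

The partition attached to $\tilde x$ satisfies $\tilde\chi_j=\chi_j$ on $F$ and $\tilde\chi_j(\cdot+v)=\chi_j$ outside $F$. So $\tilde m_\tau$ is obtained from $m_\tau$ by the same construction, with other fillers of the same height. Hence \eqref{gain} holds for $\tilde m_\tau$ and $m_\tau$, uniformly for $\tau$ in the box, and $|\tilde m_\tau|\ge|m_\tau|$.

The terms containing $\Theta$ change only through the fillers and through the mass of $1_Fm$ near $\tilde x_{i+1}$. The latter is bounded in \eqref{small}. Finally $P(\tilde m,\tilde x)=0$, because $F$ contains the combs $T(x_j)$ with $j\le i$ and misses the others. By \eqref{Gamma},
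$$\Psi(\tilde m,\tilde x)\le\Psi(m,x)-ce^{-NL}/q+p^Ce^{-1.2NL}+e^{-\alpha\lambda NL+o(N)}<\Psi(m,x),$$
since $\alpha\lambda>1$ and $\log p=o(N)$. This contradicts minimality. So all the inequalities \eqref{adm} are strict.

\step{Step 8: The equation.} In this step $p$ and $k$ are fixed, and constants may depend on them.

We can now move a single $x_i$ by a small amount $t$ of either sign. This changes $\psi_\tau$ by $O(|\tau||t|)$, and the maximizers $\tau(t)$ tend to $0$. As in Step 5, minimality gives
$$\Theta'\Big(\int\zeta_i\,dm\Big)\int\zeta_i'\,dm=0.$$
Since $\int\zeta_i'\,dm\ge\mu/2$, we conclude that $\int\zeta_i\,dm=0$ for all $i$. In particular $\Psi(m,x)=J(m)\ge J(m_\tau)$ for $\tau$ in the box.

Let $u=u_m$, and regard $J(u)=\E(u)-(1-\theta)\|u\|_q^q$ as a $C^1$ functional on $D^{s,p}$. Take a bounded $z\in\mathcal C$. Let $m^t$ be the measure associated with $u^t=(1-t)u+tz$, for small $t>0$. Then $m^t\to m$ narrowly, so $P(m^t,x)=0$. Also $\int\zeta_i\,dm^t=\int\zeta_i(-\log u^t)(u^t)^q\,dx=O(t)$.

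Let $T_\tau$ be the radial homeomorphism of $\R^n$ with Jacobian $\exp\psi_\tau(-\log u)$, and put $u_\tau=u\circ T_\tau^{-1}=u_{m_\tau}$ and $z_\tau=z\circ T_\tau^{-1}$. As $\tau\to0$, these functions converge to $u$ and $z$ almost everywhere. By Lemma \ref{basic}(3) their seminorms converge too. So they converge strongly in $D^{s,p}$.

The functions $\chi_j(-\log\cdot)$ are Lipschitz, and constant near $0$ and near $\infty$. Hence $\psi_\tau(-\log u^t)=\psi_\tau(-\log u)+O(|\tau|t)$ uniformly. So $(m^t)_\tau$ has density $e^{O(|\tau|t)}$ with respect to the measure associated with $u^t\circ T_\tau^{-1}$. By Lemma \ref{basic}(3),
$$J_x((m^t)_\tau)=J\big((1-t)u_\tau+tz_\tau\big)+O(|\tau|t+t^2).$$
This equals $J(m_\tau)+O(t)$, so the maximizers $\tau(t)$ again tend to $0$. Therefore
$$\Psi(m,x)\le\Psi(m^t,x)\le\Psi(m,x)+t\langle J'(u),z-u\rangle+o(t).$$
Thus $\langle J'(u),z-u\rangle\ge0$. By truncation, this holds for all $z\in\mathcal C$.

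Now let $z$ be the unique minimizer of $\E(z)-p\int u^{q-1}z$ in $D^{s,p}$. By rearrangement, $z\in\mathcal C$. Since $(1-\theta)q=p$, the inequality just proved reads $\langle\E'(u)-\E'(z),z-u\rangle\ge0$. Strict convexity of $\E$ forces $z=u$. Hence $\E'(u)=pu^{q-1}$, which is the required equation.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sing}}

\begin{proof}
Fix $p\ge p_0$. Constants may now depend on $p$, but not on the height of the tower. Multiplication by $S^{1/(q-p)}$ turns solutions of $(-\Delta_p)^su=Su^{q-1}$ into solutions of \eqref{eq}, so we work with the former equation.

Let $\mathcal I$ be one of the index sets $\{i\ge1\}$, $\{i\le1\}$ and $\Z$. Let $\Omega=\R^n$ in the first case, and $\Omega=\R^n\setminus\{0\}$ in the other two. Choose $N_i\in\{N,N+2\}$ arbitrarily whenever $i,i+1\in\mathcal I$.

\step{Step 1: Passage to the limit.} Apply Proposition \ref{tower} with the indices in $\mathcal I\cap[-k,k]$, and translate so that $x_1^k=0$. Along a subsequence, $x_i^k\to x_i$ for each $i$, and $m^k\to m$ vaguely. The measures $m^k$ are uniformly bounded on unit intervals. Hence $V_{m^k}\le Ce^{qy}$ and $V_{m^k}\to V_m$ almost everywhere. It follows that $u^k=u_{m^k}$ converges to $u=u_m$ almost everywhere, and that
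$$u^k,u\le C|x|^{-\beta}.$$
By \eqref{structure}, $V_m(x_i+L)\ge ce^{qx_i}$, and the gaps $x_{i+1}-x_i$ are bounded. So $u\ge c|x|^{-\beta}$ near infinity if $\mathcal I$ is unbounded above, and near the origin if $\mathcal I$ is unbounded below. If $\mathcal I$ is bounded above, then $m([0,\infty))<\infty$, so $\int_{|x|>1}u^q<\infty$. If $\mathcal I$ is bounded below, then $m((-\infty,0])<\infty$, so $u\in L^q_{\rm loc}(\R^n)$.

By \eqref{cake}, the truncation of $u^k$ between the levels $e^{-y_2}$ and $e^{-y_1}$ has energy at most $\E_{m^k}((y_1,y_2))$. By \eqref{structure} this is bounded in $k$. Here we may take $y_1=-\infty$ if $\mathcal I$ is bounded below, and $y_2=\infty$ if it is bounded above. In view of the pointwise bounds and of monotonicity, $u^k$ is therefore bounded in $W^{s,p}_{\rm loc}(\Omega)$.

Let $\varphi\in C_c^\infty(\Omega)$, and let $U\Subset\Omega$ be a neighborhood of its support. On $U\times U$, the functions $|u^k(x)-u^k(y)|^{p-2}(u^k(x)-u^k(y))$ are bounded in $L^{p/(p-1)}(|x-y|^{-n-\sigma}dx\,dy)$ and converge almost everywhere. So they converge weakly. The other terms in the weak formulation converge by dominated convergence, because $\beta(p-1)<\beta(q-1)<n$. Thus $u$ is a solution in $\Omega$.

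The solution $u$ is positive. Otherwise it would vanish outside a ball, and a test function $\varphi\ge0$ supported there would make the left-hand side negative and the right-hand side zero.

\step{Step 2: Boundedness when $\mathcal I=\{i\ge1\}$.} For $\lambda>0$, the function $w=(u-\lambda)_+$ lies in $W^{s,p}$ and has compact support. Testing with it gives $\|w\|_q^p\le\int u^{q-1}w$.

Put $\mathcal M(\lambda)=\int_{\{u>\lambda\}}u^q$. Then $\mathcal M(2\lambda)\le2^q\mathcal M(\lambda)^\alpha$, and $\mathcal M(\lambda)\to0$ as $\lambda\to\infty$. So $\mathcal M(2^j)$ decays faster than any exponential, and $u\in L^r_{\rm loc}$ for every $r<\infty$. The same test function and H\"older's inequality now give, for $\lambda'>\lambda\ge1$,
$$|\{u>\lambda'\}|\le C_r(\lambda'-\lambda)^{-q}\,|\{u>\lambda\}|^{\frac{q-1-q/r}{p-1}}.$$
For large $r$ the exponent exceeds $1$, and Stampacchia's iteration shows that $u$ is bounded.

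\step{Step 3: The solution determines the sequence $(N_i)$.} Call $y$ a \emph{marker} of $m$ if
$$m([y-L/8,y+L/8])\ge\mu/2,\qquad m([y-NL/2,y-L/2])\le\mu/4.$$
By \eqref{structure}, each $x_i$ is a marker with room to spare:
\begin{equation}\label{marker}
m([x_i-L/16,x_i+L/16])\ge3\mu/4,\qquad m([x_i-2NL/3,x_i-L/4])\le\mu/8.
\end{equation}
Conversely, every marker lies within $L/4$ of some $x_j$. Indeed, the first condition places it near a tooth, and the second rules out all teeth except a first one.

Let $m'$ be obtained in the same way from a sequence $(N_i')$. Suppose that $x_i+v$ and $x_{i+1}+v$ are markers of $m'$, lying within $L/4$ of $x_j'$ and $x_{j'}'$. Then $|x_{j'}'-x_j'-N_iL|\le L$. By \eqref{adm}, this forces $j'=j+1$ and $N_j'=N_i$. So if two of our solutions are related by a dilation, their sequences differ by a shift. Each sequence has only countably many shifts. With $\mathcal I=\{i\ge1\}$, this proves Theorem \ref{main}.

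Finally, let $\mathcal I$ be unbounded below, and suppose that $u$ is asymptotically periodic, with factor $\Lambda$. Replacing $\Lambda$ by a power, we may assume that $v=-\beta\log\Lambda$ satisfies $|v|>L$. The measure associated with $\Lambda^\beta u(\Lambda\,\cdot)$ is the translate of $m$ by $v$. The ratio of this function to $u$ tends to $1$ at the origin. So \eqref{marker} shows that $x_i+v$ is a marker of $m$ for all sufficiently negative $i$.

By the previous argument, there is $j\ne0$ with $N_{i+j}=N_i$ for all such $i$. A continuum of sequences, distinct up to shifts, fail to have this property. Taking $\mathcal I=\Z$ and $\mathcal I=\{i\le1\}$, we obtain Theorem \ref{sing}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{kernel}}

\begin{proof}
\textbf{Step 1.} The function $x\mapsto H(|x|)$ is smooth, radial and subharmonic in the unit ball, so $H$ is increasing. Hence $g$ is convex and $h$ is increasing. Direct integration gives
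$$c(1-r)^{-\sigma}\le H(r)\le C(1-r)^{-\sigma},\qquad H'(r)\le C(1-r)^{-\sigma-1}.$$
So $h\le g'\le C(1-\xi)^{-\sigma}$ and $\xi g''\le C(1-\xi)^{-\sigma-1}$. For $\xi\le\frac12$ we have $h-1+\xi h'=g'-1\le C\xi^{1/n}$. Finally $g\ge c\xi(1-\xi)^{1-\sigma}$: for $\xi\le\frac12$ use $g\ge\xi$, and otherwise integrate $g'$ over $[2\xi-1,\xi]$. This proves (1).

\step{Step 2.} Let $\phi(d)=\log(1-e^{-d})-\alpha\theta d$. This function is strictly concave, with $\phi'(L)=0$ and $\phi''(L)<0$. Moreover
$$G(d)=\mathcal Z^{-1}e^{(p-2)(\phi(d)-\phi(L))}e^{-\alpha(1+\theta)d},$$
where $c\epsilon\le\mathcal Z\le C\epsilon$ by Laplace's method. Also $(1+d^{-\sigma})e^{\sigma\phi(d)}\le C$. All the statements in (2) follow.

\step{Step 3.} Since $h\ge1$, Jensen's inequality gives $E(m)\ge|m|(\|G\|_\infty|m|)^{-\theta}$. So $S_0\ge c\epsilon^\theta$. For the upper bound, let
$$f(y)=\epsilon^{-1}\sum_{j\ge0}2^{-j}e^{-|y-jL|/\epsilon}.$$
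Since $|f'|\le f/\epsilon\le qf/2$, we have $f=f_m$ for $m=(f+f'/q)\,dy$, and $|m|=4$. Moreover $V(a)/V(a+d)\le e^{-d}$ and $f(a+d)\ge\frac12e^{-|d-L|/\epsilon}f(a)$. By (1) and (2),
$$E(m)\le C\int f^{1-\theta}\,dy\int_0^\infty(1+d^{-\sigma})e^{|d-L|/\epsilon}G(d)\,\mathrm dd\le C\epsilon^\theta.\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} F. Almgren, E. Lieb, \emph{Symmetric decreasing rearrangement is sometimes continuous}. J. Amer. Math. Soc. \textbf{2} (1989), 683--773.

\bibitem{AA} S. Aubry, G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}. Physica D \textbf{43} (1990), 199--219.

\bibitem{BMS} L. Brasco, S. Mosconi, M. Squassina, \emph{Optimal decay of extremals for the fractional Sobolev inequality}. Calc. Var. Partial Differential Equations \textbf{55} (2016), Art. 23.

\bibitem{BSY} L. Brasco, M. Squassina, Y. Yang, \emph{Global compactness results for nonlocal problems}. arXiv:1603.03597.

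\bibitem{BL} H. Brezis, E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}. Proc. Amer. Math. Soc. \textbf{88} (1983), 486--490.

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}. Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

\bibitem{CJSX} L. Caffarelli, T. Jin, Y. Sire, J. Xiong, \emph{Local analysis of solutions of fractional semi-linear elliptic equations with isolated singularities}. Arch. Ration. Mech. Anal. \textbf{213} (2014), 245--268.

\bibitem{CLO} W. Chen, C. Li, B. Ou, \emph{Classification of solutions for an integral equation}. Comm. Pure Appl. Math. \textbf{59} (2006), 330--343.

\bibitem{CFM} G. Ciraolo, A. Figalli, F. Maggi, \emph{A quantitative analysis of metrics on $\R^n$ with almost constant positive scalar curvature, with applications to fast diffusion flows}. Int. Math. Res. Not. (2018), 6780--6797.

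\bibitem{CG} G. Ciraolo, M. Gatti, \emph{On the stability of the critical $p$-Laplace equation}. J. Funct. Anal. \textbf{291} (2026), 111575.

\bibitem{CR} V. Coti Zelati, P. Rabinowitz, \emph{Homoclinic orbits for second order Hamiltonian systems possessing superquadratic potentials}. J. Amer. Math. Soc. \textbf{4} (1991), 693--727.

\bibitem{DSW} B. Deng, L. Sun, J. Wei, \emph{Sharp quantitative estimates of Struwe's decomposition}. Duke Math. J. \textbf{174} (2025), 159--228.

\bibitem{FG} A. Figalli, F. Glaudo, \emph{On the sharp stability of critical points of the Sobolev inequality}. Arch. Ration. Mech. Anal. \textbf{237} (2020), 201--258.

\bibitem{FZ} A. Figalli, Y. R.-Y. Zhang, \emph{Sharp gradient stability for the Sobolev inequality}. Duke Math. J. \textbf{171} (2022), 2407--2459.

\bibitem{KMPS} N. Korevaar, R. Mazzeo, F. Pacard, R. Schoen, \emph{Refined asymptotics for constant scalar curvature metrics with isolated singularities}. Invent. Math. \textbf{135} (1999), 233--272.

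\bibitem{LSW} J. Li, Y. Shen, Z. Wang, \emph{Asymptotic behaviors of solutions to the critical fractional $p$-Laplace equations with Hardy potential}. arXiv:2611.15648.

\bibitem{Li} Y. Y. Li, \emph{Remark on some conformally invariant integral equations: the method of moving spheres}. J. Eur. Math. Soc. \textbf{6} (2004), 153--180.

\bibitem{LiZ} Y. Y. Li, L. Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}. J. Anal. Math. \textbf{90} (2003), 27--87.

\bibitem{Lio} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, I}. Rev. Mat. Iberoamericana \textbf{1} (1985), 145--201.

\bibitem{LZ} G. Liu, Y. R.-Y. Zhang, \emph{Sharp stability for critical points of the Sobolev inequality in the absence of bubbling}. arXiv:2503.02340.

\bibitem{MW} C. Mercuri, M. Willem, \emph{A global compactness result for the $p$-Laplacian involving critical nonlinearities}. Discrete Contin. Dyn. Syst. \textbf{28} (2010), 469--493.

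\bibitem{Mo} A. Moameni, \emph{A variational principle for problems with a hint of convexity}. C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 1236--1241.

\bibitem{Sc} B. Sciunzi, \emph{Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$}. Adv. Math. \textbf{291} (2016), 12--23.

\bibitem{Se} \'E. S\'er\'e, \emph{Looking for the Bernoulli shift}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993), 561--590.

\bibitem{St} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}. Math. Z. \textbf{187} (1984), 511--517.

\bibitem{Ve} J. V\'etois, \emph{A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations}. J. Differential Equations \textbf{260} (2016), 149--161.

\bibitem{XY} M. Xu, H. Yang, \emph{The direct moving plane method for weak solutions of the fractional $p$-Laplacian}. arXiv:2609.02225.

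\bibitem{Ya} H. Yang, \emph{Asymptotic behavior of solutions to the critical $p$-Laplace equation near isolated singularities}. arXiv:2611.09440.

\bibitem{Zh} Y. R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}. arXiv:2608.09113.

\end{thebibliography}
\end{document}
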